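\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\ddiv}{div}

\newtheoremstyle{mystyle}{}{}{\itshape}{}{\scshape}{.}{ }{}
\theoremstyle{mystyle}
\swapnumbers
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{On Stable Strong Factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every birational map of smooth projective varieties in characteristic~$0$
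lifts to a map of projective bundles which has a strong factorization up to standard flips.
On an open subset, flips are not needed: Zariski's factorization theorem holds stably
in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

A birational map can become simpler when it is viewed inside a variety of larger dimension.
For example, Tevelev \cite{Te} proves that every embedded resolution is induced by a toric morphism,
which a theorem of De Concini and Procesi \cite{CP} lets him dominate by a sequence of smooth blow-ups.
The two-sided version of this domination is the strong factorization conjecture
of Hironaka and Abhyankar, due to Oda in the toric case. It predicts that a birational map of smooth
projective varieties is resolved by a variety which is an iterated smooth blow-up of both.
(A \emph{smooth blow-up} is a blow-up of a smooth variety in a smooth irreducible center.
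The ground field $k$ is algebraically closed.)

For surfaces this follows from a theorem of Zariski. For threefolds in characteristic~$0$
it was recently proved by Tschinkel and Zhang \cite{TZ}.
In higher dimension it is open even for toric varieties. The known substitutes
allow blow-ups and blow-downs to alternate \cite{W2,AKMW}, or are local along a valuation \cite{Cu1,Ka},
or are toric and pass through singular varieties \cite{AP}.
We prove a version which is global, holds in every dimension,
uses only smooth varieties, and has no alternation.
To get it we add extra dimensions and allow one more kind of step.

For $a>b\ge2$, let $\Delta$ be the variety of $a\times b$ matrices of rank at most~$1$, and let
$\Delta^+\to\Delta\leftarrow\Delta^-$ be its small resolutions with fibers $\bP^{a-1}$ and $\bP^{b-1}$ over~$0$.
A \emph{standard flip} of type $(a,b)$ is a birational map $Z^+\dashrightarrow Z^-$ of smooth projective varieties,
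given by morphisms $Z^+\to \bar Z\leftarrow Z^-$ to a projective variety,
which locally on $\bar Z$ is a smooth base change of this model.
The canonical class has degree $b-a<0$ on the lines in $\bP^{a-1}$.
So a standard flip, like a smooth blow-down, goes in the direction of the minimal model program.

\begin{Theorem}\label{main}
Let $\phi:X\dashrightarrow X'$ be a birational map of smooth projective varieties
of dimension $n\ge2$ in characteristic~$0$, and let $N\ge n$.
Then there is a commutative diagram
$$
\begin{matrix}
P&\longleftarrow&Z&\longrightarrow&P'\\
\downarrow&&&&\downarrow\\
X&&\overset{\phi}{\dashrightarrow}&&X'
\end{matrix}
$$
where
\begin{itemize}
\item $P=X\times\bP^{2N-1}$, and $P'$ is a projective bundle over $X'$;
\item $Z$ is smooth and projective, and $Z\to P$, $Z\to P'$ are birational morphisms;
\item $Z\to P$ is a composition of smooth blow-downs and standard flips of smooth projective varieties over $P$,
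and the same holds for $Z\to P'$ over~$P'$;
\item over the complements of subbundles $\Lambda\subset P$ and $\Lambda'\subset P'$ of codimension~$N$,
both morphisms are compositions of smooth blow-ups.
\end{itemize}
\end{Theorem}

Thus any two birational smooth projective varieties are the bases of Mori fiber spaces
produced from a single variety by two runs of the minimal model program,
neither of which ever leaves the smooth category.

The proof takes the weak factorization theorem as its input.
We assemble all its steps into one variety with a $\bG_m$-action,
reversing the passage from cobordisms to factorizations in \cite{W1}
(compare the geometric realizations of \cite{ORSW}).
The variety is built from a concave family of divisors, as in the work of Ilten and S\"u\ss\ \cite{IS}.
We then truncate it at both ends by a version of Lerman's symplectic cut \cite{Le},
and moving a cut gives wall crossings of the kind studied by Thaddeus \cite{Th}.
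The point is to cut with $N$ extra coordinates instead of one.
Then every wall crossing has the same sign with respect to the canonical class,
whichever end we move.

Flips can be avoided if we only ask for an open subset which surjects onto the base.
In fact Zariski's theorem, that a birational \emph{morphism} of smooth surfaces is a composition of blow-ups,
then holds in all dimensions and characteristics.
The hypothesis below is satisfied by the morphisms considered in \cite{Te}.

\begin{Theorem}\label{zariski}
Let $f:Y\to X$ be a birational morphism of smooth projective varieties in any characteristic.
Suppose that $\Exc(f)$ is contained in a divisor with smooth irreducible components.
Then there exist
\begin{itemize}
\item a composition of smooth blow-ups $Z\to X\times\bP^N$, for some $N$;
\item a vector bundle of rank $N$ over $Y$
\end{itemize}
such that the total space of the bundle is isomorphic over $X$ to an open subset of~$Z$.
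\end{Theorem}

In particular, for every $y\in Y$ the Nagata ring $\cO_{Y,y}(t_1,\ldots,t_N)$ is an iterated
monoidal transform of a local ring of $X\times\bP^N$.
Without extra variables, local factorization fails in dimension three \cite{Sa,Sh}.
The proof uses dilatations, in the manner of N\'eron's smoothening.

\begin{Corollary}\label{maps}
Let $X\dashrightarrow X'$ be a birational map of smooth projective varieties,
either in characteristic~$0$ or of dimension~$3$.
Then some vector bundle over an iterated smooth blow-up of $X$ is isomorphic over $X'$
to an open subset of an iterated smooth blow-up of $X'\times\bP^N$.
\end{Corollary}

Flips can also be avoided if we allow an arbitrary auxiliary factor and forget the projection to~$X$.
This is a form of the Eilenberg swindle.

\begin{Proposition}\label{swindle}
Let $X$ and $X'$ be birational smooth projective varieties in characteristic~$0$.
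Then there is a smooth projective variety $Q$ such that $X\times Q$ and $X'\times Q$
have a common iterated smooth blow-up.
\end{Proposition}

These results fall short of the conjecture itself, which we do not prove in any new dimension.
In the toric setting, removing the flips from Theorem~\ref{main} would already prove Oda's conjecture:
an orbit closure in $Z$ which maps birationally onto $X$ would be an iterated smooth blow-up of both $X$ and~$X'$.

\section{Proof of Theorem~\ref{main}}

A weak factorization is a path from $X$ to $X'$ which goes up and down.
The idea is to lay this path out along the fibers of a projective bundle,
so that traversing a step in either direction only adds a new piece to the total space.
To keep everything projective, we first arrange for an ample divisor to travel along the path.

By Hironaka's principalization theorem \cite{Hi}, there are compositions of smooth blow-ups
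$Y\to X$ and $g:Y'\to X'$, with simple normal crossings exceptional divisors,
such that $Y\dashrightarrow X'$ and $Y'\dashrightarrow X$ are morphisms.
By the weak factorization theorem \cite[Theorem~0.1.1]{AKMW},
the map $Y\dashrightarrow Y'$ is a composition of smooth blow-ups and blow-downs
in which every intermediate variety has a projective morphism to $Y$ or to $Y'$,
compatible with the birational identifications.
So all these varieties are projective and map to both $X$ and $X'$.

From now on we allow the center of a smooth blow-up to be a divisor.
In this case the blow-up is the identity and its exceptional divisor is the center.
We identify divisors with their pull-backs to higher models.

\begin{Lemma}\label{path}
There are smooth projective varieties $Y=V_0,V_1,\ldots,V_r=Y'$, all mapping birationally to $X$ and $X'$,
divisors $L_j$ on $V_j$, rational numbers $t_0<\ldots<t_{r+1}$,
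and $\bQ$-divisors $H(\tau)$ for $\tau\in[t_0,t_{r+1}]\cap\bQ$, such that
\begin{enumerate}
\item for $1\le j\le r$, one of $V_{j-1},V_j$ is the blow-up of the other, which we call $S_j$,
in a smooth irreducible center $C_j$, and the exceptional divisor $E_j$ satisfies
$$L_j=L_{j-1}-E_j;$$
\item $H(\tau)=H(t_j)+(\tau-t_j)L_j$ for $\tau\in[t_j,t_{j+1}]$;
\item $H(t_j)$ is an ample $\bQ$-divisor on $S_j$ for $1\le j\le r$,
and $H(\tau)$ is an ample $\bQ$-divisor on $V_j$ for $\tau\in[t_j,t_{j+1}]\setminus\{t_1,\ldots,t_r\}$;
\item $L_0=0$, and $L_r$ is the pull-back of a divisor on $X'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Start with any ample divisor on $Y$ and with slope $L_0=0$.
We follow the weak factorization and insert blow-ups of divisors where necessary.
Suppose that, at some time after the last break, we are on a variety $V$
with an ample $\bQ$-divisor $H$ moving with slope~$L$.

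{\bf Case I: the next step is a blow-up with exceptional divisor $E$.}
Change the slope to $L-E$. For small $\varepsilon>0$ the divisor $H+\varepsilon(L-E)$ is ample on the blow-up,
so we can continue. This also applies to the blow-up of a smooth divisor.
Therefore we can subtract any smooth divisor from the slope, in an arbitrarily short time.

{\bf Case II: the next step is a blow-down $\pi:V\to S$ with center of codimension at least~$2$.}
Let $E$ be the exceptional divisor and let $e$ be a line in a fiber of $\pi$, so that $E\cdot e=-1$.
A $\bQ$-divisor of degree $0$ on $e$ is the pull-back of its push-forward.
Choose an ample $\bQ$-divisor $A$ on $S$ such that $H-A$ is ample on~$V$.
Choose an integer $m>0$ such that $m(H-A)$ is integral and $L+m(H-A)$ is very ample.
Subtracting a general member of this linear system, we change the slope to a divisor
$$M\sim-m(H-A).$$
During the next $1/m$ units of time, the numerical class of the moving divisor
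travels along the segment from $H$ to $A$. It is ample until it reaches~$A$.

The number $d=-M\cdot e=mH\cdot e$ is a positive integer.
Shortly before reaching $A$, subtract $E$ from the slope $d-1$ times in quick succession.
The new slope $M'=M-(d-1)E$ has degree $-1$ on $e$.
Follow it until the moving divisor has degree $0$ on~$e$.
Since $M'$ does not depend on the timing, the final class can be made as close to $A$ as we like.
So the final divisor is the pull-back of an ample $\bQ$-divisor on $S$,
and the divisors before it are ample on $V$ by convexity.
Now change the slope to $M'-E$. It has degree $0$ on $e$, so it is a divisor on $S$,
and we continue on $S$ for a short time.

Eventually we arrive at $Y'$ with some slope $L$.
Let $F$ be an effective $g$-exceptional divisor such that $-F$ is $g$-ample. Its components are smooth.
Choose an integer $m>0$ and a divisor $A'$ on $X'$ such that $L-mF+A'$ is very ample.
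Subtract a general member of this linear system, and then the components of $mF$ one at a time.
The resulting slope is linearly equivalent to $-A'$, which gives (4).
\end{proof}

Let $K=k(X)$, and regard all the divisors as living on one smooth projective model $\tilde V$
dominating every~$V_j$. For a $\bQ$-divisor $D$ put
$$H^0(D)=\{f\in K^*:\ \ddiv f+D\ge0\}\cup\{0\}.$$
Take variables $y=(y_1,\ldots,y_N)$ and $z=(z_1,\ldots,z_N)$.
For $\alpha\in\bZ^N$ let $|\alpha|$ be the sum of its entries.
Given rational numbers $s<t$ in $[t_0,t_{r+1}]$, define
$$
R_{s,t}=k\oplus\bigoplus_{d>0}\ \bigoplus_{\substack{\alpha,\beta\in\bZ_{\ge0}^N\\|\alpha|+|\beta|=d}}
H^0\left(\frac{d}{t-s}\,H\Bigl(\frac{t|\alpha|+s|\beta|}{d}\Bigr)\right)y^\alpha z^\beta\ \subset\ K[y,z].
$$
The slopes $L_j$ decrease, so $H$ is concave. Therefore $R_{s,t}$ is a subring, graded by~$d$. Let
$$Z_{s,t}=\Proj R_{s,t}.$$

We describe $Z_{s,t}$ by charts.
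Let $S(\tau)$ be the variety on which $H(\tau)$ is ample according to Lemma~\ref{path}.
Let $L^-(\tau)$ and $L^+(\tau)$ be the left and right slopes of $H$ at $\tau$
(at $t_0$ and $t_{r+1}$ both denote the only slope).
For $u\in\bZ$, let $\cA_u(\tau)$ be the push-forward to $S(\tau)$ of
$$\cO_{\tilde V}(uL^+(\tau))\quad\text{if }u\ge0,\qquad \cO_{\tilde V}(uL^-(\tau))\quad\text{if }u\le0.$$
It is a subsheaf of the constant sheaf~$K$.
The \emph{nodes} of $[s,t]$ are $s$, $t$, and the numbers $t_j$ between them.

\begin{Lemma}\label{charts}
$Z_{s,t}$ is a projective variety with function field $K(\bP^{2N-1})$.
It is covered by the relative spectra over $S(\tau)$ of the algebras
\begin{equation}\label{chart}
\bigoplus_{|\alpha|+|\beta|=0}\cA_{|\alpha|}(\tau)\,y^\alpha z^\beta,
\end{equation}
one for each node $\tau$ and each pair $1\le a,b\le N$.
Here all entries of $\alpha,\beta\in\bZ^N$ are non-negative,
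except that $\alpha_a$ is arbitrary if $\tau>s$, and $\beta_b$ is arbitrary if $\tau<t$.
\end{Lemma}

\begin{proof}
Choose $d>0$ such that, for every node $\tau$, the divisor $D_\tau=\frac d{t-s}H(\tau)$ is very ample on $S(\tau)$,
and the numbers $p=d\frac{\tau-s}{t-s}$ and $q=d\frac{t-\tau}{t-s}$ are integers.
Let $R'\subset R_{s,t}$ be the finitely generated subalgebra generated by all elements
$$\sigma=f\,y_a^pz_b^q,\qquad f\in H^0(D_\tau),\quad \tau\text{ a node}.$$

We claim that $R_{s,t}$ is integral over $R'$.
Let $\nu$ be a valuation of $K(y,z)$ which is non-negative on $R'$.
Put $\lambda=\min\nu(y_a)$ and $\mu=\min\nu(z_b)$.
For a $\bQ$-divisor $D$, let $\nu(D)$ be the value of its local equation at the center of $\nu|_K$ on $\tilde V$.
Since $D_\tau$ has no base points, some $f\in H^0(D_\tau)$ has $\nu(f)=-\nu(D_\tau)$. Therefore
$$(\tau-s)\lambda+(t-\tau)\mu\ge\nu(H(\tau))$$
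at every node. Both sides are affine between consecutive nodes,
so the inequality holds for all rational $\tau\in[s,t]$.
Hence $\nu$ is non-negative on every summand of $R_{s,t}$, which proves the claim.

The field $K(y,z)$ is finitely generated, so $R_{s,t}$ is finite over $R'$ by finiteness of integral closure.
Thus $Z_{s,t}$ is projective and is covered by the affine open sets $(\sigma\ne0)$.

Fix $\sigma\ne0$ as above, and let $U\subset S(\tau)$ be the complement of the support of $\ddiv f+D_\tau$.
These affine sets cover $S(\tau)$.
The coordinate ring of $(\sigma\ne0)$ is spanned by the elements $hy^\alpha z^\beta$,
with $h\in K$ and $|\alpha|+|\beta|=0$, whose product with $\sigma^m$ lies in $R_{s,t}$ for $m\gg0$.
This forces the stated signs of the exponents. For $u=|\alpha|$ and $m\gg0$ we have
$$\frac{md}{t-s}\,H\Bigl(\tau+\frac{u(t-s)}{md}\Bigr)=mD_\tau+uL^\pm(\tau),$$
where $\pm$ is the sign of $u$. So the remaining condition is that
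$$\ddiv h+uL^\pm(\tau)+m(\ddiv f+D_\tau)\ge0\quad\text{for }m\gg0,$$
that is, $h\in\Gamma(U,\cA_u(\tau))$.
This gives the charts \eqref{chart}, and the function field can be read off from any of them.
\end{proof}

Notice that the charts at a node depend on $s$ and $t$ only through whether the node is
the left end, the right end, or interior.
The charts at an end which is not one of $t_1,\ldots,t_r$ depend only on the interval $[t_j,t_{j+1}]$ containing it.
In particular,
$$Z_j:=Z_{t_0,t},\qquad t_j<t<t_{j+1},$$
does not depend on $t$, and $Z_r=Z_{t_0,t_{r+1}}$. We set $Z=Z_r$.
Since $L_0=0$, the charts show that $Z_0=Y\times\bP^{2N-1}$, with homogeneous coordinates $[y:z]$.

\begin{Lemma}\label{wall}
Let $1\le j\le r$ and let $c$ be the codimension of $C_j$ in $S_j$. Then $Z_j$ is smooth, and
\begin{itemize}
\item if $V_j$ is a blow-up of $V_{j-1}$, then $Z_j$ is a smooth blow-up of $Z_{j-1}$;
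\item otherwise $Z_j\dashrightarrow Z_{j-1}$ is a standard flip of type $(N+1,c)$ over $Z_{t_0,t_j}$.
\end{itemize}
\end{Lemma}

\begin{proof}
By induction $Z_{j-1}$ is smooth. Put $\bar Z=Z_{t_0,t_j}$.
The charts at the nodes $t_0,\ldots,t_{j-1}$ are common to $Z_{j-1}$, $\bar Z$, and $Z_j$.
We compare the remaining charts, locally over $S_j$.

Fix the index $a$. Let $U\subset S_j$ be a small affine open set,
with a smooth morphism $x=(x_1,\ldots,x_c):U\to\bA^c$ such that $I=(x_1,\ldots,x_c)$ is the ideal of $C_j\cap U$.
Put
$$B=\cO(U)[y_1/y_a,\ldots,y_N/y_a].$$
One of $L_{j-1},L_j$ is a divisor on $S_j$, as specified below.
Let $\ell\in K$ generate its invertible sheaf on $U$, and put
$$\zeta_i=z_i/(\ell y_a),\qquad i=1,\ldots,N.$$
In the formulas below, $i$ and $l$ run through all their values, while $b$ and $m$ label the charts.

{\bf Case I: $V_j$ is a blow-up of $S_j=V_{j-1}$.}
Here $\ell$ generates $\cO(L_{j-1})$. Over $U$, the sheaf $\cA_u(t_j)$ equals $\ell^uI^u$ for $u\ge0$
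and $\ell^u\cO_U$ for $u\le0$.
So both $Z_{j-1}$ and $\bar Z$ have the chart $B[\zeta_i]$ at the right end, and $\bar Z=Z_{j-1}$.
On the $m$-th standard chart of the blow-up of $U$, the sheaf $\cO(L_j)$ is generated by $\ell x_m$.
So the charts of $Z_j$ at $t_j$ and at the right end are
$$B[\zeta_b,\ \zeta_i/\zeta_b,\ x_l/\zeta_b]\qquad\text{and}\qquad B[x_l/x_m,\ \zeta_i/x_m].$$
These are the standard charts of the blow-up of the ideal $(x_l,\zeta_i)\subset B[\zeta_i]$.
As $U$ and $a$ vary, these ideals define a subvariety of $Z_{j-1}$ isomorphic to $C_j\times\bP^{N-1}$.
It is smooth, and it is closed because it is complete.

{\bf Case II: $V_{j-1}$ is a blow-up of $S_j=V_j$, and $c\ge2$.}
Here $\ell$ generates $\cO(L_j)$. Over $U$, the sheaf $\cA_u(t_j)$ equals $\ell^u\cO_U$ for $u\ge0$
and $\ell^uI^{-u}$ for $u\le0$.
On the $m$-th chart of the blow-up of $U$, the sheaf $\cO(L_{j-1})$ is generated by $\ell/x_m$.
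Put $\zeta_0=1$ and let $i$ run from $0$ to $N$. The remaining charts are
\begin{align*}
\bar Z:&\qquad B[x_l\zeta_i],\\
Z_{j-1}:&\qquad B[x_l/x_m,\ x_m\zeta_i],\qquad 1\le m\le c,\\
Z_j:&\qquad B[\zeta_i/\zeta_b,\ x_l\zeta_b],\qquad 0\le b\le N.
\end{align*}
In the last line, $b=0$ gives the chart at the right end and $b>0$ gives the charts at~$t_j$.
If we replace $B$ by $k[x_1,\ldots,x_c]$, the first ring becomes the coordinate ring of the variety $\Delta$
of $(N+1)\times c$ matrices $(x_l\zeta_i)$ of rank at most~$1$.
The second line becomes the standard atlas of $\Delta^-$, which remembers $[x]\in\bP^{c-1}$.
The third becomes the standard atlas of $\Delta^+$, which remembers $[\zeta]\in\bP^N$.
Our charts are obtained from these by the smooth base change $\Spec B\to\bA^c$.
Also, $N+1>n\ge c$.

In both cases every chart of $Z_j$ or $Z_{j-1}$ maps to a chart of $\bar Z$,
so the birational maps to $\bar Z$ are morphisms.
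For each chart of $\bar Z$, we have exhibited an open subset of its preimage which is proper over it
(for a common chart, the chart itself).
This open subset is then the whole preimage, because the preimage is separated and irreducible.
The lemma follows.
\end{proof}

We now have a sequence of smooth blow-downs and standard flips
\begin{equation}\label{left}
Z=Z_r\dashrightarrow\ldots\dashrightarrow Z_0=Y\times\bP^{2N-1}\to\ldots\to X\times\bP^{2N-1}=P.
\end{equation}
To see that it takes place over $P$, we check that $Z_{t_0,t}\dashrightarrow P$ is a morphism for every~$t$.
Each chart maps to some $S(\tau)$, and hence to $X$.
The charts at $t_0$ contain the functions $y_i/z_b$ and $z_i/z_b$, because $L_0=0$.
All other charts contain $y_i/y_a$ and $z_i/y_a$, because $-L^-(\tau)$ is effective, so that $1\in\cA_{-1}(\tau)$.
Thus $[y:z]$ is a morphism.

Let $\Lambda=(z=0)\subset P$. The charts at $t_0$ cover exactly the open subset $(z\ne0)$ of $Y\times\bP^{2N-1}$.
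This subset is proper over $P\setminus\Lambda$, so it is the whole preimage of $P\setminus\Lambda$ in~$Z$.
Therefore $Z\to P$ is a composition of smooth blow-ups over $P\setminus\Lambda$.

It remains to treat $P'$. Replace $H(\tau)$ by $H(-\tau)$ and interchange $y$ with $z$.
This reverses the order of the $V_j$ and changes the signs of the $L_j$.
It preserves conditions (1)--(3) of Lemma~\ref{path}, and it does not change the ring $R_{t_0,t_{r+1}}$.
The wall crossings in Lemma~\ref{wall} use only these conditions. So, by moving $s$ instead of $t$,
we get a sequence of smooth blow-downs and standard flips from $Z$ to
$$\Proj_{Y'}\Sym\bigl(\cO(L_r)^{\oplus N}\oplus\cO^{\oplus N}\bigr).$$
By condition (4), this is the pull-back of a projective bundle $P'$ over $X'$,
and so it is an iterated smooth blow-up of $P'$.
If $\ell$ is a local generator of $\cO(L_r)$ on $X'$, then $[\ell y:z]$ are homogeneous coordinates on $P'$.
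We have $L_j\ge L_r$ for all $j$, so the arguments following \eqref{left} apply to these coordinates,
with $\Lambda'=(\ell y=0)$.
The diagram commutes because both maps from $Z$ to the bases are given by the inclusion
$K\subset K(\bP^{2N-1})$.
This proves Theorem~\ref{main}.

\section{Proof of Theorem~\ref{zariski}, Corollary~\ref{maps}, and Proposition~\ref{swindle}}

We embed $Y$ in $M=X\times\bP^N$ and blow up divisors of $Y$ inside $M$.
This does not change $Y$, but it magnifies the normal directions
until $Y$ has a tubular neighborhood in the Zariski topology.

Choose a closed embedding $h=[h_0:\ldots:h_N]:Y\hookrightarrow\bP^N$ such that the divisor $(h_0=0)$ is smooth,
and embed $Y$ in $M$ by $(f,h)$.
Let $D\subset Y$ be a reduced divisor with smooth components which contains $\Exc(f)$ and $(h_0=0)$.
Put $Y^\circ=Y\setminus D$. The map
$$\psi:\,Y^\circ\times\bA^N\to M,\qquad
(y,\xi)\mapsto\bigl(f(y),\,[h_0:h_1+h_0\xi_1:\ldots:h_N+h_0\xi_N]\bigr)$$
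is an open immersion. Its image is disjoint from $D$, since $f(Y^\circ)\cap f(D)=\emptyset$.
It sends the zero section to $Y^\circ\subset M$.
So its differential identifies $Y^\circ\times\bA^N$ with the restriction to $Y^\circ$
of the normal bundle $\cN$ of $Y$ in $M$.

Let $T_m$ be the total space of $\cN(-mD)$. It contains $Y^\circ\times\bA^N$ as an open subset.
The $\xi_i$ are fiberwise linear functions on $\cN$ with poles along $D$.
Fix $c>0$ so large that they are regular on $T_c$ and vanish over~$D$.
Then the same formula defines a morphism $\psi:T_c\to M$,
which sends the fiber over each $y\in D$ to the point $y\in M$.

Put $m=2c+2$. Let $Z\to M$ be obtained by blowing up each component of $D$ in turn, $m$ times each,
always inside the proper transform of $Y$.
This makes sense because each center is a Cartier divisor on that proper transform,
which therefore remains isomorphic to $Y$.

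\begin{Lemma}\label{tube}
The birational map $T_m\dashrightarrow Z$ induced by $\psi$ is an open immersion.
\end{Lemma}

\begin{proof}
Fix a closed point $y\in D$. Let $w_1,\ldots,w_N$ generate the ideal of $Y$ in a small affine neighborhood
$U\subset M$ of $y$. Lift a local equation of each component of $D$ to $U$.
Let $\tilde\delta$ be the product of the lifts, and let $\delta=\tilde\delta|_Y$.
If $\tilde e$ is one of the lifts, the blow-up of $(w,\tilde e)$ has the chart $\cO(U)[w/\tilde e]$.
This chart contains the proper transform of $Y\cap U$, with ideal $(w/\tilde e)$.
By induction,
$$\Spec\cO(U)[w_1/\tilde\delta^m,\ldots,w_N/\tilde\delta^m]$$
is an open subset of $Z$.

The $w_i$ induce fiber coordinates $\bar w_i$ on $\cN$.
Then $\eta_i=\bar w_i/\delta^c$ and $\theta_i=\bar w_i/\delta^m$ are fiber coordinates on $T_c$ and $T_m$.
Near the point $(y,0)\in T_c$ we have
$$\psi^*w_i\equiv\delta^c\eta_i\pmod{(\eta)^2},\qquad \psi^*\tilde\delta\equiv\delta\pmod{(\eta)}.$$
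The first congruence holds over $Y^\circ$ by our identification of $\cN$,
and hence everywhere because $(\eta)/(\eta)^2$ is locally free.

The natural map $T_m\to T_c$ is given by $\eta=\delta^{c+2}\theta$,
and it sends the whole fiber over $y$ to $(y,0)$. So in a neighborhood of that fiber,
$$\psi^*w_i\equiv\delta^m\theta_i\pmod{\delta^{m+1}},\qquad\psi^*\tilde\delta\equiv\delta\pmod{\delta^2}.$$
Therefore $\psi^*(w_i/\tilde\delta^m)$ is regular near the fiber and is congruent to $\theta_i$ modulo~$\delta$.
It follows that $T_m\dashrightarrow Z$ is regular near this fiber and injective on it.

Over $Y^\circ$ the map is an open immersion, whose image lies over $M\setminus D$.
The fibers over distinct points of $D$ lie over distinct points of $D\subset M$.
So $T_m\to Z$ is an injective birational morphism to a smooth variety.
By Zariski's main theorem it is an open immersion.
\end{proof}

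This open immersion commutes with the projections to $X$, so Theorem~\ref{zariski} is proved.

To prove Corollary~\ref{maps}, use principalization to find an iterated smooth blow-up of $X$ which maps to $X'$.
Then use embedded resolution to blow up further, with centers over the exceptional locus of this morphism,
until the preimage of that locus is a divisor with simple normal crossings.
Both steps are possible in characteristic~$0$ by \cite{Hi},
and on smooth threefolds in any characteristic by theorems of Abhyankar, see \cite{Cu2}.
Now apply Theorem~\ref{zariski} to the resulting morphism to $X'$.

Finally we prove Proposition~\ref{swindle}.
Take a weak factorization $X=X_0,X_1,\ldots,X_q=X'$ through smooth projective varieties,
and let $Y_i$ be the one of $X_{i-1},X_i$ which is a blow-up of the other.
Put $Q=X_1\times\ldots\times X_{q-1}$.
Blowing up one factor at a time, we see that $Y_1\times\ldots\times Y_q$ is an iterated smooth blow-up of both
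$$X_0\times\ldots\times X_{q-1}=X\times Q\qquad\text{and}\qquad X_1\times\ldots\times X_q\simeq X'\times Q.$$

\end{document}
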